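\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\bS}{\mathbb{S}}\newcommand{\bR}{\mathbb{R}}\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}\newcommand{\bL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cN}{\mathcal{N}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cQ}{\mathcal{Q}}\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}\newcommand{\fl}{\mathfrak{l}}
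\newcommand{\bg}{\mathbf{g}}\newcommand{\bm}{\mathbf{m}}\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\sech}{sech}\DeclareMathOperator{\arccosh}{arccosh}

\title{Minimal products in the sphere from isoparametric leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $P\times\bS^1$ embeds as a minimal hypersurface of the round sphere for every isoparametric submanifold $P$ of codimension two. This includes all products $\bS^p\times\bS^q\times\bS^r\times\bS^1$. For every isoparametric hypersurface $M\subset\bS^{n-1}$, we then embed $M\times\Sigma_h$ minimally in $\bS^{n+1}$ for a set of genera $h$ of density one. In particular, every sphere of dimension at least four contains closed embedded minimal hypersurfaces of infinitely many explicit diffeomorphism types and bounded volume. The proofs use a compactness theorem for weighted geodesics, degree theory, and a doubling construction that requires no nondegeneracy.
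\end{abstract}

\maketitle

\section{Introduction}

We construct closed embedded minimal hypersurfaces of the sphere that are products of an isoparametric leaf with a circle or with a surface of high genus. No restriction is placed on the multiplicities of the leaf, and a single isoparametric hypersurface yields infinitely many topological types in one sphere.

Lawson~\cite{Law} embedded every closed orientable surface minimally in $\bS^3$. In higher dimensions it is not understood which manifolds occur as embedded minimal hypersurfaces. Most known examples come from the symmetry reduction of Hsiang--Lawson~\cite{HL} and its extension to isoparametric foliations.

Firester and Tsiamis~\cite[Theorem 1.1]{FT} associate three minimal hypersurfaces of $\bS^n$ to an isoparametric hypersurface $M\subset\bS^{n-1}$. Two are sphere bundles over the focal manifolds (Type I). The third is a product $M\times\bS^1$ (Type II), which was also obtained by Lai--Wei~\cite{LW}. Inside $\bS^n$, the leaf $M$ is an isoparametric submanifold of codimension two that lies in an equator, and both constructions rely on the reflection across that equator. Our first theorem removes this hypothesis.

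\begin{theorem}\label{thm:circle}
Let $P^d\subset\bS^{d+2}$ be any closed connected isoparametric submanifold, with $d\geq1$. Then $\bS^{d+2}$ contains a closed embedded minimal hypersurface diffeomorphic to $P\times\bS^1$, which is a union of submanifolds parallel to $P$.
\end{theorem}

The choice $P=M$ recovers the existence of the Type II hypersurfaces. One may also take $P=M\times\bS^k$ for any $k\geq1$, or a principal orbit of the isotropy representation of any symmetric space of rank three; see Table~\ref{table}. The case $k=1$ gives a minimal $M\times\bT^2$ in $\bS^{n+1}$, which is the starting point for our main result. We write $\Sigma_h$ for the closed orientable surface of genus $h$.

\begin{theorem}\label{thm:genus}
Let $M\subset\bS^{n-1}$ be any closed connected isoparametric hypersurface, with $n\geq3$. There is an integer $j_0$ such that, for every $j\geq j_0$ and every $\ell\geq\ell_0(M,j)$, the sphere $\bS^{n+1}$ contains a closed embedded minimal hypersurface
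\[
\mathbf S_{M,j,\ell}\cong M\times\Sigma_{j\ell+1}.
\]
These hypersurfaces have the following properties.
\begin{enumerate}[(i)]
\item Their volumes are bounded by a constant depending only on $M$.
\item For fixed $j$ and $\ell\to\infty$, they subconverge as varifolds to an embedded minimal $M\times\bT^2$ with multiplicity two.
\end{enumerate}
In particular, the set of $h$ for which $M\times\Sigma_h$ embeds minimally in $\bS^{n+1}$ has natural density one.
\end{theorem}

Taking $M$ to be an equator, we obtain the following consequence.

\begin{corollary}\label{cor}
For every $n\geq4$, the product $\bS^{n-3}\times\Sigma_h$ embeds as a minimal hypersurface of $\bS^n$ for a set of genera $h$ of density one, with volume bounded independently of $h$. Hence $\bS^n$ contains closed embedded minimal hypersurfaces of bounded volume and arbitrarily large first Betti number.
\end{corollary}

\begin{table}[ht]
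\centering
\begin{tabular}{|l|c|l|}
\hline
Minimal hypersurface & Sphere & Range\\ \hline\hline
$M\times\bS^k\times\bS^1$ & $\bS^{n+k}$ & all $M\subset\bS^{n-1}$, all $k\geq1$\\
$\bS^p\times\bS^q\times\bS^r\times\bS^1$ & $\bS^{p+q+r+2}$ & all $p,q,r\geq1$\\
$\mathrm{SO}(4)/\bZ_2^{3}\times\bS^1$ & $\bS^{8}$ & \\
$\mathrm{SU}(4)/\bT^3\times\bS^1$ & $\bS^{14}$ & \\
$\mathrm{SO}(7)/\bT^3\times\bS^1$, \ $\mathrm{Sp}(3)/\bT^3\times\bS^1$ & $\bS^{20}$ & \\ \hline
$\bS^p\times\Sigma_h$ & $\bS^{p+3}$ & all $p\geq1$\\
$\bS^p\times\bS^q\times\Sigma_h$ & $\bS^{p+q+3}$ & all $p,q\geq1$\\
$\mathrm{SU}(3)/\bT^2\times\Sigma_h$ & $\bS^{9}$ & \\
$F_4/\mathrm{Spin}(8)\times\Sigma_h$ & $\bS^{27}$ & \\ \hline
\end{tabular}
\smallskip
\caption{Examples from Theorem~\ref{thm:circle} (top) and Theorem~\ref{thm:genus} (bottom). In each of the lower rows, $h$ ranges over a set of density one that depends on the first factor.}
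\label{table}
\end{table}

Our results strengthen the Type II part of \cite[Theorem 1.1]{FT}. We do not extend the Type I part or the capillary families of that paper, and we do not know whether every genus occurs in Theorem~\ref{thm:genus}.

\begin{remark}
Minimal products $\bS^p\times\bS^q\times\bS^1$ were found by Carlotto--Schulz~\cite{CS} for $p=q$ and by Firester--Tsiamis~\cite{FT0} in general. For $\bS^p\times\bS^q\times\bS^r\times\bS^1$, the case $p=q=r$ is credited to \cite{CS} in \cite{FT}. Zhang~\cite{Zh1} treats large comparable $p,q,r$ by perturbing a self-shrinker, and in \cite{Zh2} obtains further products of isoparametric hypersurfaces with large multiplicities.

The results closest to Theorem~\ref{thm:genus} concern the case where $M$ is a sphere. Wang~\cite{Wang} embeds $\bS^1\times\Sigma_h$ minimally in $\bS^4$ for every odd $h$. Zhang~\cite[Theorem 1.3]{Zh2} embeds $\bS^d\times\Sigma_h$ in $\bS^{d+3}$ for large odd $h$ and $d\geq d_0(h)$, so that the dimension depends on the genus. Unbounded first Betti number in a fixed sphere was also obtained by Kapouleas--Zou~\cite{KZ} in $\bS^4$ and by Ko~\cite{Ko} in $\bS^n$ for $4\leq n\leq7$. We know of no earlier such family for $n\geq8$.
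\end{remark}

\begin{remark}
The proof of Theorem~\ref{thm:circle} follows White's strategy~\cite{Wh} of deforming the problem to a model and computing a degree. As in Choi--Schoen~\cite{ChS}, positivity of curvature prevents sheets from coming together. The additional difficulty here is to keep the profile curves away from the singular boundary of the leaf space.

The proof of Theorem~\ref{thm:genus} uses the doubling method of Kapouleas--Yang~\cite{KY}, in the linearized form of Kapouleas~\cite{Kap}. The necks are placed along parallel circles as in Kapouleas--McGrath~\cite{KM}, and the resulting balancing condition resembles the bouncing Jacobi fields of Liu--Pacard--Wei~\cite{LPW}. Chu--Stern~\cite{ChuS} locate necks variationally, for surfaces of index one in generic metrics. The tori that we double are not explicit, and we know neither their index nor whether they are nondegenerate or isolated. We therefore carry out the gluing over a finite-dimensional family containing all of them, and select a solution with the Conley index.
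\end{remark}

\section{Preliminaries}

\subsection{Isoparametric submanifolds of the sphere}

A submanifold $P^d\subset\bS^{d+r}\subset\bR^{d+r+1}$ is \emph{isoparametric} if its normal bundle is flat and its principal curvatures along parallel normal fields are constant. Suppose that $P$ is closed and connected. Fix $p_0\in P$ and identify the Euclidean normal space at $p_0$ with $\bR^{r+1}$. We use the following structure theory, due to Terng~\cite{Ter}; see also \cite[Chapter 6]{PT}.

Every $v\in\bR^{r+1}$ extends to a global parallel normal field $v(p)$. There are linear forms $\alpha_1,\dots,\alpha_d$ of norm one, repeated according to multiplicity and positive at $p_0$, such that the map
\[
\Pi:P\times X\to\bS^{d+r},\qquad \Pi(p,v)=v(p),\qquad X:=\{v\in\bS^r:\alpha_i(v)>0\text{ for all }i\},
\]
is a diffeomorphism onto an open set. It keeps the two factors orthogonal, is isometric on each $\{p\}\times X$, and stretches the $i$-th principal direction of $P$ by $\alpha_i(v)/\alpha_i(p_0)$. If $P$ lies in a proper linear subspace, the $\alpha_i$ do not depend on the complementary coordinates.

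\subsection{The minimal surface equation}\label{sec:equation}

Set $w:=\alpha_1\cdots\alpha_d$, and use the convention $H=\operatorname{div}\nu$. A closed embedded hypersurface $S\subset X$, called the \emph{profile}, produces the closed embedded hypersurface $\Pi(P\times S)\cong P\times S$. The latter has mean curvature $H_S+\partial_\nu\log w$ and volume proportional to $\int_Sw$. It is therefore minimal if and only if $S$ is stationary for $\int_Sw$.

When $r=2$, the profiles are geodesics of $w^2g_{\bS^2}$. We call them \emph{$w$-geodesics} and parametrize them by spherical arclength $\sigma$. They satisfy
\begin{equation}\label{eq:geodesic}
\nabla_{\gamma'}\gamma'=\mathsf k\,\nu,\qquad \mathsf k=\partial_\nu\log w.
\end{equation}
With $\delta:=\min_i\alpha_i$, we have
\begin{equation}\label{eq:concave}
|\nabla\log w|\leq \frac d\delta,\qquad \nabla^2\log w=-\sum_{i=1}^d\bigl(g_{\bS^2}+\alpha_i^{-2}\nabla\alpha_i\otimes\nabla\alpha_i\bigr)<0 .
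\end{equation}
The linearization of \eqref{eq:geodesic} in the direction $J\nu$ is the Jacobi equation
\begin{equation}\label{eq:jacobi}
(wJ')'+wQJ=0,\qquad Q:=1+\mathsf k^2-\nabla^2\log w(\nu,\nu)>0 .
\end{equation}

For Theorem~\ref{thm:genus}, we regard $M\subset\bS^{n-1}$ as an isoparametric submanifold of $\bS^{n+1}$, so that $r=3$. Its normal space is $\bR^2\times\mathbb C$, and its weight $w_M$ is a product of linear forms on $\bR^2$. Consider the points $(v_1,v_2,v_3e^{\mathrm i\vartheta})$ of its chamber with $v_3>0$. They form a product $X\times\bS^1$, where $X\subset\bS^2$ is the chamber of the weight $w=w_Mv_3$. The profiles in this set are the minimal surfaces of the metric
\begin{equation}\label{eq:metric}
\bg:=w_M\,(g_{\bS^2}+v_3^2\,d\vartheta^2).
\end{equation}
The $\bg$-area of a torus $\gamma\times\bS^1$ is $2\pi\int_\gamma w\,d\sigma$.

\subsection{The Conley index}\label{sec:conley}

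A compact set is \emph{isolating} for a smooth vector field if no complete orbit contained in it meets its boundary. Its Conley index is a pointed homotopy type with the following properties~\cite{Con}.
\begin{enumerate}[(a)]
\item It depends only on the union of the complete orbits in the set, and it is trivial if there are none.
\item It is constant along homotopies of vector fields for which the set remains isolating. In particular, it is unchanged by $C^0$-small perturbations.
\item The index of a product is the smash product of the indices.
\item If the field points strictly into a compact domain $U$, the index is $U_+$, the space $U$ with a disjoint base point.
\end{enumerate}
In $\bR^K$, the Euler characteristic of the index equals the Brouwer degree of the field up to sign~\cite{McC}.

\section{Construction of closed profile curves}\label{sec:curves}

In this section, $w=\alpha_1\cdots\alpha_d$ is an arbitrary product of $d\geq1$ linear forms of norm one on $\bR^3$ whose chamber $X\subset\bS^2$ is non-empty. Then $X$ is a convex open disc. Fix $v_*\in X$, and let $w_t$ be the product of the normalizations of $(1-t)\alpha_i+t\langle v_*,\cdot\rangle$, with chamber $X_t\ni v_*$. This family deforms $w_0=w$ into the rotationally symmetric weight $w_1=\langle v_*,\cdot\rangle^d$. We show that simple closed geodesics cannot degenerate along it, and then we count them.

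\subsection{ODE analysis}

\begin{lemma}\label{lem:basic}
The $w$-geodesics have the following properties.
\begin{enumerate}[(i)]
\item No maximally extended $w$-geodesic carries a positive solution of \eqref{eq:jacobi}.
\item Every closed $w$-geodesic $\gamma$ satisfies $\max_\gamma w\geq e^{-1}\max_Xw$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $J>0$, then $wJ'$ is strictly decreasing. After reversing the orientation if necessary, we have $wJ'\leq-c<0$ on a terminal interval $[\sigma_0,b)$. The positivity of $J$ then forces $\int_{\sigma_0}^bw^{-1}d\sigma<\infty$. This is impossible for $b=\infty$, because $w\leq1$. For $b<\infty$ the curve converges to a point of $\partial X$, so $w\leq b-\sigma$ and the integral again diverges. This proves (i).

For (ii), let $v$ be a maximum point of $w$, which we may assume is not on $\gamma$. Let $p\in\gamma$ be a nearest point to $v$, at distance $r$, and let $\nu$ be the normal at $p$ pointing toward $v$. The second derivative test gives $\mathsf k(p)\leq\cot r$. Since $\log w$ is concave on the segment from $p$ to $v$, we get $\log w(v)-\log w(p)\leq r\,\mathsf k(p)\leq r\cot r\leq1$.
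\end{proof}

The next lemma rules out thin regions that run into the boundary of the chamber. It treats the sides and corners of $X$ together.

\begin{lemma}\label{lem:cusp}
Let $D\subset X$ be a smooth open set whose relative boundary $\Gamma$ is a properly embedded union of $w$-geodesics. If $\int_D\delta^{-2}\,dA<\infty$, then every component of $\Gamma$ is compact.
\end{lemma}

\begin{proof}
Suppose that $\gamma:[0,b)\to X$ is an end of a non-compact component, so that $\delta,w\to0$ along $\gamma$. By \eqref{eq:concave}, the parameter $\hat\sigma:=\int_0^\sigma\delta^{-1}$ tends to infinity as $\sigma\uparrow b$.

\smallskip\noindent\textbf{Step 1: the weight decays exponentially.}
Let $y=\langle\gamma,v_*\rangle$. Since every $\alpha_i(v_*)$ is positive, equation \eqref{eq:geodesic} gives
\[
(wy')'=w\Bigl(\sum_i\frac{\alpha_i(v_*)}{\alpha_i(\gamma)}-(d+1)y\Bigr)\geq c\,\frac w\delta\qquad\text{near }b,
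\]
for some $c>0$. We integrate and use $|y'|\leq1$ to see that $I(\sigma):=\int_\sigma^bw\delta^{-1}$ satisfies $cI\leq w$. Hence $dI/d\hat\sigma=-w\leq-cI$. The bound $|w'|\leq Cw/\delta$ gives $w\leq CI$, and therefore
\begin{equation}\label{eq:decay}
w\leq Ce^{-c\hat\sigma}\qquad\text{along }\gamma .
\end{equation}

\smallskip\noindent\textbf{Step 2: the domain is thin.}
Use spherical Fermi coordinates $(\sigma,r)$ along $\gamma$, with $r$ increasing into $D$. Rescale by $\delta(\gamma(\sigma_0))^{-1}$ around $\gamma(\sigma_0)$. On a coordinate box of small fixed size, the coefficients of \eqref{eq:geodesic} are then uniformly bounded with their derivatives. By hypothesis, the rescaled area of $D$ in this box tends to zero as $\sigma_0\uparrow b$. Thus $\Gamma$ has points in the middle of the box at positive height $o(1)$.

The arc of $\Gamma$ through such a point cannot cross $\{r=0\}$, so its slope is $o(1)$. By continuous dependence on initial data, it is a positive graph across the box that tends to zero in $C^1$. These graphs are disjoint and finite in number. The lowest ones fit together into a $w$-geodesic $r=f(\sigma)$, defined near $b$, which in the original scale satisfies
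\[
f>0,\qquad f=o(\delta),\qquad f'=o(1).
\]

\smallskip\noindent\textbf{Step 3: the width cannot decrease.}
The round metric is $dr^2+E^2d\sigma^2$ with $E=\cos r-\mathsf k\sin r$. The function $r\mapsto\log(wE)$ is concave by \eqref{eq:concave}, and it is critical at $r=0$ by \eqref{eq:geodesic}. So $\partial_r(wE)\leq0$ for $0\leq r\leq f$. Along the graph, put $W=(E^2+f'^2)^{1/2}$ and $p=wf'/W$. The Euler--Lagrange equation of $\int wW\,d\sigma$ gives
\[
p'=\frac{E\,\partial_r(wE)+f'^2\,\partial_rw}{W}\leq(f'\,\partial_r\log w)\,p,\qquad\text{where }\ f'\,\partial_r\log w=o(\delta^{-1}).
\]
If $p$ were negative somewhere, Gronwall's inequality would give $p\leq-c'e^{-c\hat\sigma/2}$ near $b$, with $c'>0$. This contradicts \eqref{eq:decay}, since $|p|\leq w(\sigma,f)\leq2w(\sigma,0)$. Hence $f'\geq0$, which is incompatible with $0<f\to0$.
\end{proof}

\begin{proposition}\label{prop:compact}
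The set $\cC$ of pairs $(t,\gamma)$, where $t\in[0,1]$ and $\gamma\subset X_t$ is a simple closed $w_t$-geodesic, is compact in the smooth topology.
\end{proposition}

\begin{proof}
Let $(t_k,\gamma_k)\in\cC$ with $t_k\to t$. Suppose first that points $p_k,p_k'\in\gamma_k$ converge to the same point of $X_t$, while their distance along $\gamma_k$ stays bounded below. The curves are simple and have locally bounded curvature, so along a subsequence the tangent lines at $p_k$ and $p_k'$ have the same limit. With suitable orientations, the parametrizations starting at $p_k$ and at $p_k'$ converge on compact intervals to the same maximal $w_t$-geodesic.

On each such interval, the second parametrization is a normal graph $f_k$ over the first. At a zero of $f_k$ the two would be tangent, because $\gamma_k$ is simple. ODE uniqueness would then give $f_k\equiv0$, contrary to the choice of the points. So $f_k$ has a sign. The quotients $|f_k|/(|f_k(0)|+|f_k'(0)|)$ subconverge to a non-trivial Jacobi field $J\geq0$ on the whole limit geodesic. Such a field is positive, contradicting Lemma~\ref{lem:basic}(i).

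It follows that a subsequence of $\gamma_k$ converges smoothly with multiplicity one, on compact subsets of $X_t$, to a properly embedded union $\Gamma$ of $w_t$-geodesics. It is non-empty by Lemma~\ref{lem:basic}(ii). The discs $D_k\subset X_{t_k}$ bounded by $\gamma_k$ subconverge to a smooth open set $D$ with relative boundary $\Gamma$. Writing $\alpha_{i,k}$ for the factors of $w_{t_k}$, the Gauss--Bonnet theorem for $w_{t_k}^2g_{\bS^2}$ reads
\[
2\pi=\int_{D_k}(1-\Delta\log w_{t_k})\,dA=\int_{D_k}\Bigl(1+d+\sum_i\alpha_{i,k}^{-2}\Bigr)dA .
\]
Fatou's lemma gives $\int_D\delta^{-2}\,dA\leq2\pi$, so $\Gamma$ has a compact component by Lemma~\ref{lem:cusp}. The connected curves $\gamma_k$ converge smoothly to it.
\end{proof}

\subsection{The degree count}

We count closed geodesics with a finite-dimensional reduction that will be used again in Section~\ref{sec:genus}. For a smooth map $\psi:\bS^2\to\bR^K$ and $\xi\in\bR^K$, define
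\begin{equation}\label{eq:penalty}
\bm(\gamma):=\int_\gamma\psi\,w\,d\sigma,\qquad \cP_\xi(\gamma):=\int_\gamma w\,d\sigma+\tfrac12|\bm(\gamma)-\xi|^2 .
\end{equation}
A curve is critical for $\cP_\xi$ exactly when it is stationary for the weight $(1+a\cdot\psi)w$, where $a=\bm(\gamma)-\xi$.

\begin{proposition}\label{prop:reduction}
The chamber $X$ contains a simple closed $w$-geodesic. Moreover, there exist $\psi$, an open set $\cO\subset\bR^K$, and a smooth family $\{\gamma_\xi\}_{\xi\in\cO}$ of simple closed curves in $X$ with the following properties. Write $\cA(\xi):=\cP_\xi(\gamma_\xi)$ and $a(\xi):=\bm(\gamma_\xi)-\xi$.
\begin{enumerate}[(i)]
\item The curve $\gamma_\xi$ is critical for $\cP_\xi$, with positive definite second variation, and $\nabla\cA=-a$.
\item We have $|a\cdot\psi|<\frac12$, and $\gamma_\xi$ is an unstable geodesic for the weight $(1+a\cdot\psi)w$.
\item The field $\nabla\cA$ has an isolating set $B\subset\cO$ whose index has non-zero Euler characteristic.
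\end{enumerate}
\end{proposition}

\begin{proof}
Define $\bm_t$ and $\cP_{t,\xi}$ by \eqref{eq:penalty} with $w_t$ in place of $w$.

\smallskip\noindent\textbf{Step 1: the choice of $\psi$.}
If $(t,\gamma)\in\cC$ and $\xi=\bm_t(\gamma)$, then $\gamma$ is critical for $\cP_{t,\xi}$, with second variation
\[
\int_\gamma(J'^2-QJ^2)\,w_t\,d\sigma+\Bigl|\int_\gamma J\,\partial_\nu\psi\,w_t\,d\sigma\Bigr|^2 .
\]
The first term has finitely many non-positive eigenvalues. The sum is positive definite if the components of $\partial_\nu\psi$ include large multiples of the corresponding eigenfunctions. This property is open in $(t,\gamma)$, and it persists when components are added to $\psi$. By Proposition~\ref{prop:compact}, a single $\psi$ works on all of $\cC$.

For $(t',\xi')$ near $(t,\bm_t(\gamma))$, the implicit function theorem now gives a unique critical point of $\cP_{t',\xi'}$ near $\gamma$. In particular, the map $(t,\gamma)\mapsto(t,\bm_t(\gamma))$ is locally injective on $\cC$, so the pairs of distinct points that it identifies form a compact set. Each such pair is separated by a bump function whose support meets only one of the two curves. After adding finitely many components to $\psi$, the map is injective. Let $\cZ$ be its image.

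A local homeomorphism that is injective on a compact set is injective near that set. The local branches therefore form a single smooth family $\gamma_{t,\xi}$ over a neighborhood of $\cZ$ in $[0,1]\times\bR^K$. The function $\cA_t(\xi)=\cP_{t,\xi}(\gamma_{t,\xi})$ has gradient $\xi-\bm_t(\gamma_{t,\xi})$, whose zero set is exactly $\cZ$. Since $\cZ$ is compact, the Brouwer degree of $\nabla\cA_t$ is independent of $t$.

\smallskip\noindent\textbf{Step 2: the model weight.}
The simple closed $w_1$-geodesics are the profiles of the embedded minimal rotation hypersurfaces $\bS^d\times\bS^1\subset\bS^{d+2}$. By Otsuki's theorem, the Clifford hypersurface is the only one~\cite{Ots1,Ots2}; see also \cite[Theorem 1.5]{FT}. Its profile is the circle $\langle v,v_*\rangle^2=\frac d{d+1}$, of length $2\pi/\sqrt{d+1}$. On this circle \eqref{eq:jacobi} becomes $J''+2(d+1)J=0$, which has no non-zero solution with that period.

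Suppose that $\dot\xi$ lies in the kernel of $\nabla^2\cA_1$ at the unique critical point. Then $\dot a=0$, so the variation $\dot\gamma$ is a Jacobi field and vanishes. Hence $\dot\xi=D\bm_1(\dot\gamma)=0$. The degree is thus $\pm1$. In particular $\nabla\cA_0$ has a zero, which gives a simple closed $w$-geodesic.

\smallskip\noindent\textbf{Step 3: the isolating set.}
Set $t=0$. Closed $w$-geodesics are unstable because $Q>0$. So (i) and (ii) hold on a small neighborhood $\cO$ of the critical set of $\cA$. Let $B_0\subset\cO$ be a compact neighborhood of that set. There is an $\eta>0$ such that $\cA$ varies by at least $\eta$ along every complete gradient orbit in $B_0$ that meets $\partial B_0$.

By Sard's theorem, we can cut $B_0$ into finitely many pieces $B_0\cap\{c_{i-1}\leq\cA\leq c_i\}$, where the $c_i$ are regular values and $c_i-c_{i-1}<\eta$. Each piece is isolating, and their degrees add up to $\pm1$. We take $B$ to be a piece of non-zero degree.
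\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
Proposition~\ref{prop:reduction} provides a simple closed geodesic $\gamma$ for the weight of $P$. By Section~\ref{sec:equation}, the hypersurface $\Pi(P\times\gamma)\cong P\times\bS^1$ is embedded and minimal.
\end{proof}

\section{Construction of profiles of high genus}\label{sec:genus}

We now apply Proposition~\ref{prop:reduction} to $w=w_Mv_3$. For $\xi$ near $B$, the torus $T=\gamma_\xi\times\bS^1$ is minimal in the metric $\bg_\xi:=(1+a\cdot\psi)\bg$, with $\bg$ as in \eqref{eq:metric}. We will join two copies of $T$ by $j$ rings of $\ell$ catenoidal necks, and then choose $\xi$ and the positions of the rings.

Let $z$ be the signed $\bg_\xi$-distance to $T$. We write the induced metric of $T$ and its Jacobi operator as
\[
e^{2\omega(u)}(du^2+d\vartheta^2),\qquad e^{-2\omega}\cL,\qquad \cL:=\Delta+q(u),\qquad\Delta:=\partial_u^2+\partial_\vartheta^2,
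\]
where $u\in\bR/L\bZ$ and $L=L(\xi)$. To make these coordinates smooth in $\xi$, orient $\gamma_\xi$ counterclockwise in a fixed chart of $X$. The angle of its tangent minus $2\pi u/L$ is then periodic, and we fix the origin of $u$ by requiring the mean of this function to lie in $2\pi\bZ$.

By Proposition~\ref{prop:reduction}(ii), the lowest eigenvalue of $-\partial_u^2-q$ is negative. With $\Psi:=\psi/(1+a\cdot\psi)$, we also define
\[
\cL^\sharp v:=\cL v-e^{2\omega}\,\partial_z\Psi\cdot\frac1{2\pi}\int_Tv\,\partial_z\Psi\,e^{2\omega}\,du\,d\vartheta .
\]
On functions of $u$ alone, $-\cL^\sharp$ represents the second variation of $\cP_\xi$. It is invertible on these functions by Proposition~\ref{prop:reduction}(i).

\subsection{Auxiliary quantities}

A configuration of rings is a tuple $x_1<\dots<x_j<x_{j+1}:=x_1+1$, taken modulo $\bZ(1,\dots,1)$. We put $u_i:=Lx_i$. For $c\geq0$, let $\Lambda$ be the lowest eigenvalue of the quadratic form
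\[
\int(\varphi'^2-q\varphi^2)\,du+2c\sum_i\varphi(u_i)^2\qquad\text{on }\bR/L\bZ .
\]
It is simple, with a positive eigenfunction $\varphi_0$, and it is smooth in $(\xi,x,c)$. If $\int\varphi_0^2=1$, first order perturbation theory gives
\begin{equation}\label{eq:hadamard}
\partial_c\Lambda=2\sum_i\varphi_0(u_i)^2,\qquad \partial_{u_i}\Lambda=4c\,\varphi_0(u_i)^2\,Y_i,\qquad Y_i:=\frac{\varphi_0'(u_i+)+\varphi_0'(u_i-)}{2\varphi_0(u_i)} .
\end{equation}
Fix a smooth, unbounded, non-decreasing function $\varpi$ that vanishes on $[0,2]$. Since $\Lambda<0$ at $c=0$, the equation $\Lambda+\varpi(c)=0$ determines a smooth positive function $c=c(\xi,x)$. We evaluate $\Lambda$, $\varphi_0$ and $Y_i$ at this value from now on. The gluing will take place where $c<2$, so that $\Lambda=0$, and $Y_i$ will turn out to be the force on the $i$-th ring.

\begin{lemma}\label{lem:forces}
There is a $j_0\geq2$ such that the following hold for $j\geq j_0$ and $\xi\in B$.
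\begin{enumerate}[(i)]
\item If $Y_1=\dots=Y_j=0$, then $c<1$.
\item There is an $\ve\in(0,1/j)$, independent of $(\xi,x)$, such that $Y_{i+1}>Y_i$ whenever $x_{i+1}-x_i\leq\ve$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $-\max q\leq\Lambda=-\varpi(c)\leq0$, so $\Lambda$ and $c$ are bounded independently of $j$. The function $y=\varphi_0'/\varphi_0$ jumps by $2c$ at each $u_i$ and satisfies $y'=-y^2-q-\Lambda$ elsewhere. If all the $Y_i$ vanish, then $y$ passes from $c$ to $-c$ on every interval $(u_i,u_{i+1})$. If also $c\geq1$, it crosses the range $[-1,1]$, in which $|y'|\leq C$. Every interval then has length at least $2/C$, which is impossible for large $j$.

For (ii), we test the quadratic form on the lowest eigenfunction of $-\partial_u^2-q$ and find $\Lambda\leq-C^{-1}+Cjc$. Since $\Lambda=0$ when $c\leq2$, this bounds $c$ below by a positive constant depending on $j$. Next, $y$ has mean zero and satisfies $y'\leq C+2c\sum_i\delta_{u_i}$ as a distribution, so $|y|\leq Cj$. The claim follows from
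\[
Y_{i+1}-Y_i=2c-\int_{u_i}^{u_{i+1}}(y^2+q+\Lambda)\,du .\qedhere
\]
\end{proof}

Fix $j\geq j_0$, and introduce the compact sets
\[
U:=\{x: x_{i+1}-x_i\geq\ve\text{ for all }i\},\qquad \cN:=\{(\xi,x)\in B\times U: c(\xi,x)\leq1\}.
\]

\begin{proposition}\label{prop:critical}
There is an $\eta>0$ with the following property. Let $F$ and $\mu_1,\dots,\mu_j>0$ be smooth functions near $\cN$ such that
\[
|\nabla_\xi F-\nabla\cA|<\eta,\qquad |\mu_i\,\partial_{x_i}F-Y_i|<\eta\qquad\text{on }\cN .
\]
Then $F$ has a critical point in $\cN$.
\end{proposition}

\begin{proof}
Consider the field $V=(\ve'\nabla\cA,Y)$, with $\ve'>0$. By Lemma~\ref{lem:forces}(ii), $Y$ points strictly into $U$. Hence $B\times U$ is isolating, and it remains so along the linear homotopy from $Y(\xi,x)$ to $Y(\xi_0,x)$, for a fixed $\xi_0\in B$. Its index is therefore the smash product of the index of $B$ with $U_+$. This has non-zero rational homology by Proposition~\ref{prop:reduction}(iii) and the K\"unneth formula.

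By \eqref{eq:hadamard}, the derivative of $c$ along $(0,Y)$ is a combination of the $Y_i^2$ with negative coefficients. Lemma~\ref{lem:forces}(i) shows that it is negative on the compact set $(B\times U)\cap\{c\geq1\}$. For small $\ve'$, the derivative along $V$ is negative there too. A complete orbit in $B\times U$ cannot meet this set, since $c$ would be unbounded in backward time. Thus $\cN$ is isolating and has the same non-trivial index.

For small $\eta$, the field $(\ve'\nabla_\xi F,(\mu_i\partial_{x_i}F)_i)$ consequently has a complete orbit in $\cN$. The function $F$ increases strictly along this field away from its critical points, so the orbit accumulates at a critical point.
\end{proof}

\subsection{The initial surfaces}

From now on $\ell$ is large, and $(\xi,x)$ ranges over a small compact neighborhood of $\cN$ on which $c<2$. Constants may depend on $M$ and $j$, but not on $\ell,\xi,x$. We write
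\[
A\lesssim A'\qquad\text{if}\qquad|A|\leq C\ell^{C}A',
\]
whereas $O(\cdot)$ allows no power of $\ell$. The necks will be exponentially small in $\ell$, so most estimates can afford this polynomial loss. Dependence on $(\xi,x)$ is understood after moving the $u_i$ to fixed positions by diffeomorphisms of the circle that are translations near these points.

All functions will be \emph{invariant} under $\vartheta\mapsto-\vartheta$ and $\vartheta\mapsto\vartheta+2\pi/\ell$. We call such a function \emph{oscillatory} if it has mean zero on every circle $\{u=\text{const}\}$. Oscillatory functions satisfy $\int|\partial_\vartheta v|^2\geq\ell^2\int v^2$, so on them $\cL=\cL^\sharp:H^2\to L^2$ has a uniformly bounded inverse. Consequently, $\cL^\sharp$ has a uniformly bounded inverse on all invariant functions.

Let $p_i=(u_i,0)$ and $\omega_i=\omega(u_i)$. Let $\mathsf d_i$ be $2\pi$ times the sum of the Dirac masses, relative to $du\,d\vartheta$, at the $\ell$ points in the orbit of $p_i$. Near $p_i$, and by symmetry near its images, we use the coordinates
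\[
(u-u_i,\vartheta)=r(\cos\theta,\sin\theta),\qquad R:=e^{\omega_i}r .
\]
A condition such as $R\geq R_0$ describes the complement of all the discs $\{R<R_0\}$.

\begin{lemma}\label{lem:LD}
There are numbers $\kappa,t_1,\dots,t_j$, bounded above and below by positive constants, and an invariant function $\phi$, all depending smoothly on $(\xi,x)$, with the following properties. Put
\[
\tau:=\ell^{-1}e^{-\kappa\ell},\qquad\tau_i:=t_i\tau,\qquad\fl_i:=\log(2R/\tau_i)-1 .
\]
\begin{enumerate}[(i)]
\item We have $\cL\phi=\sum_i\tau_i\mathsf d_i$ and $\nabla_{\xi,x}\tau_i\lesssim\tau$. For $R\geq\tau^{1/2}$, we have $\tau\leq\phi\lesssim\tau$.
\item For $R\geq\tau$ and $r\leq1/2\ell$, we have
\begin{equation}\label{eq:expansion}
\phi-\tau_i\log\frac{2R}{\tau_i}-\beta_iR\cos\theta\lesssim\tau R^2,\qquad\text{where}\quad e^{\omega_i}\beta_i=\kappa\ell\tau_iY_i+O(\tau).
\end{equation}
The corresponding scale-invariant bounds hold for derivatives.
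\item Given an invariant $\Theta\in L^2$ and $\fc\in\bR^j$, there are $v$ and $\fb\in\bR^j$, depending linearly on these data, such that
\[
\cL v=\Theta+\sum_i\fb_i\mathsf d_i,\qquad\lim_{R\to0}(v-\fb_i\fl_i)=\fc_i\ \text{ at }p_i .
\]
Moreover, $\fb\lesssim\|\Theta\|_{L^2}+|\fc|$. The same bound holds for $v-\fb_i\fl_i$ on the discs $r\leq1/\ell$, and for $v$ outside them.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: the ansatz.}
Let $G_i$ be the oscillatory solution of $\cL G_i=\mathsf d_i-\ell\,\delta_{u_i}(u)$. On the infinite cylinder, the same equation with $\Delta$ in place of $\cL$ is solved by
\[
G_i^0=\log\bigl|1-e^{-\ell|u-u_i|+\mathrm i\ell\vartheta}\bigr|,\qquad G_i^0=\log(\ell r)-\tfrac\ell2|u-u_i|+O(\ell^2r^2)\quad\text{for }r\leq1/\ell .
\]
Multiply $G_i^0$ by a fixed cutoff in $u-u_i$ whose support avoids the other rings, and subtract the result from $G_i$. The difference $\tilde G_i$ is oscillatory, and $\cL\tilde G_i$ is bounded in $L^4$ together with its parameter derivatives. Hence $\tilde G_i$ and its parameter derivatives are bounded in $W^{2,4}\subset C^1$. We look for $\phi$ in the form
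\[
\phi=\ell\tau\varphi(u)+\sum_i\tau_iG_i,\qquad \sum_it_i=1 .
\]
After division by $\ell\tau$, the conditions $\cL\phi=\sum_i\tau_i\mathsf d_i$ and $\phi-\tau_i\log(2R/\tau_i)\to0$ at $p_i$ become
\begin{equation}\label{eq:matching}
\varphi''+q\varphi=\sum_it_i\delta_{u_i},\qquad \varphi(u_i)-\kappa t_i=\frac1\ell\Bigl(t_i\log\frac{2e^{\omega_i}}{t_i}-\sum_kt_k\tilde G_k(p_i)\Bigr).
\end{equation}

\smallskip\noindent\textbf{Step 2: solving the system.}
Without the terms of order $1/\ell$, the system is solved by $\kappa=1/2c$ and $t_i=2c\,\varphi(u_i)$, where $\varphi$ is the multiple of $\varphi_0$ for which $\sum t_i=1$. Its linearization in $(\varphi,t,\kappa)$, including this normalization, is a Fredholm operator $H^1\times\bR^{j+1}\to H^{-1}\times\bR^{j+1}$ of index zero. An element of the kernel satisfies
\[
\dot\varphi''+q\dot\varphi=\sum_i\dot t_i\delta_{u_i},\qquad\dot\varphi(u_i)=\kappa\dot t_i+\dot\kappa t_i,\qquad\sum_i\dot t_i=0 .
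\]
Pairing the first equation with $\varphi$ gives $\dot\kappa\sum t_i^2=0$. Then $\dot\varphi$ is a multiple of $\varphi_0$, and the last equation makes it zero. The linearization is thus invertible.

The implicit function theorem solves \eqref{eq:matching} within $O(1/\ell)$ of this solution, with bounded parameter derivatives and a uniformly invertible linearization. By the ODE, the one-sided derivatives of $\varphi$ also change by $O(1/\ell)$.

\smallskip\noindent\textbf{Step 3: the estimates.}
We have $\phi=\tau_i\log(2R/\tau_i)+O(\tau)$ on the discs $r\leq1/\ell$, and $\phi=\ell\tau\varphi+O(\tau)$ outside them. This completes the proof of (i).

On the disc, the function $\phi-\tau_i\log(2R/\tau_i)$ has $C^1$ norm $\lesssim\tau$, since the terms in $|u-u_i|$ cancel. It is even in $\vartheta$ and vanishes at $p_i$, where its $u$-derivative is $\kappa\ell\tau_iY_i+O(\tau)$. Its Laplacian is $-q\phi$. After we add $\frac14q(u_i)\tau_ir^2\log r$, the Laplacian has $C^{0,1/2}$ norm $\lesssim\tau$. Schauder estimates and Taylor's theorem now give (ii), because $\log r\lesssim1$ for $R\geq\tau$.

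For (iii), we first remove the oscillatory part of $\Theta$, using $H^2\subset C^0$. What remains is the linearization of the two conditions of Step 1 in the variables $(\ell\tau\varphi,\tau_i)$, since $\partial_{\tau_i}\bigl(\tau_i\log(2R/\tau_i)\bigr)=\fl_i$. We solve the linearization of \eqref{eq:matching} with the data divided by $\ell\tau$, and set
\[
\fb_i=\tau(\dot t_i-\ell\dot\kappa t_i),\qquad v=\ell\tau(\dot\varphi-\ell\dot\kappa\varphi)+\sum_i\fb_iG_i .
\]
The factors of $\tau$ cancel, and the bounds follow.
\end{proof}

Fix a smooth function $\chi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define $\Phi:=\phi$ for $R\geq2\tau^{1/2}$, and
\[
\Phi:=\tau_i\arccosh(R/\tau_i)+\chi(R/2\tau_i)\,\beta_iR\cos\theta\qquad\text{for }\tau_i\leq R\leq\tau^{1/2}.
\]
In between we interpolate with $\chi(R/\tau^{1/2})$. By \eqref{eq:expansion}, the two expressions differ there by $\lesssim\tau^2$, together with their scale-invariant derivatives. The \emph{initial surface}
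\[
S_0:=\{z=\pm\Phi\}
\]
is smooth, connected and embedded. It consists of two tori joined by $j\ell$ necks, so it has genus $j\ell+1$. We orient it by the normal $\nu$ pointing out of $\{|z|<\Phi\}$.

On a neck we use the coordinates $(s,\theta)$, where $R=\tau_i\cosh s$ and $s$ has the sign of $z$. The part $R\leq2\tau_i$ is an exact catenoid for the flat metric $e^{2\omega_i}(du^2+d\vartheta^2)+dz^2$. The Jacobi operator of this catenoid is $R^{-2}\cL_0$, and the unit translation in the $u$-direction has normal component $-Z$, where
\[
\cL_0:=\partial_s^2+\partial_\theta^2+2\sech^2s,\qquad Z:=\sech s\cos\theta .
\]

Let $\rho$ be a smooth invariant function that equals $R$ for $r\leq1/2\ell$ and is comparable to $1/\ell$ elsewhere, with scale-invariant derivative bounds. We adjust it by a factor $1+O(\tau)$ on $|s|\leq2$, so that $d\hat A:=\rho^{-2}dA_{\bg_\xi}$ equals $ds\,d\theta$ on $|s|\leq1$. The metric $\rho^{-2}\bg_\xi$ on $S_0$ has uniformly bounded geometry and area $\lesssim1$. We write $\|\cdot\|_k$ for its $C^{k,1/2}$ norm.

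We extend \eqref{eq:penalty} to surfaces, with the normalization appropriate to two sheets:
\[
\bm(S):=\frac1{4\pi}\int_S\psi\,dA_{\bg},\qquad \cP_\xi(S):=\frac1{4\pi}|S|_{\bg}+\frac12|\bm(S)-\xi|^2 .
\]
Put $b:=\bm(S)-\bm(\gamma_\xi)$. Up to a term depending only on $\xi$, we have $\cP_\xi(S)=\frac1{4\pi}|S|_{\bg_\xi}+\frac12|b|^2$. Let $S_f$ be the $\bg_\xi$-normal graph of $f$ over $S_0$, and define $\cE(f)$ by
\begin{equation}\label{eq:E}
\frac{d}{d\epsilon}\Big|_{\epsilon=0}\cP_\xi(S_{f+\epsilon\dot f})=\frac1{4\pi}\int_{S_0}\cE(f)\,\dot f\,d\hat A\qquad\text{for all smooth }\dot f .
\end{equation}
Explicitly, $\cE(f)$ is $\rho^2\bigl((1+b\cdot\Psi)H+b\cdot\partial_\nu\Psi\bigr)$, computed on $S_f$ in the metric $\bg_\xi$, times a Jacobian factor that equals $1$ at $f=0$. It is invariant when $f$ is. We write
\[
\cE(f)=\cE(0)-\bL f+\cQ(f),\qquad\bL:=-D\cE(0).
\]
Finally, $f^\pm$ denote the restrictions of $f$ to the two sheets, viewed as functions on $T$ and extended by zero. For any such pair we put $f^e=\frac12(f^++f^-)$ and $f^o=\frac12(f^+-f^-)$.

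\begin{lemma}\label{lem:errors}
The following estimates hold.
\begin{enumerate}[(i)]
\item We have $b(S_0)\lesssim\tau^2$ and $\|\cE(0)\|_0\lesssim\tau^2$. For $R\leq\tau^{1/2}$,
\[
\cE(0)=-\cL_0\zeta_i+O\bigl(\tau^2(1+|s|)\bigr),\qquad\zeta_i:=\chi(R/2\tau_i)\,\beta_i\tau_i\,|\sinh s|\cos\theta .
\]
\item If $\|f\|_2,\|\tilde f\|_2\leq\tau^{3/2}$, then $\|\cQ(f)-\cQ(\tilde f)\|_0\lesssim\tau^{-1}(\|f\|_2+\|\tilde f\|_2)\|f-\tilde f\|_2$.
\item Up to errors whose $\|\cdot\|_0$ norm is $\lesssim\tau^{1/4}\|f\|_2$, we have
\[
\bL f=\cL_0f\quad\text{for }R\leq4\tau^{1/4},\qquad(\bL f)^\pm=\rho^2e^{-2\omega}(\cL f^e\pm\cL^\sharp f^o)\quad\text{for }R\geq\tfrac12\tau^{3/4}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The parts of $S_0$ and $T$ with $R\leq2\tau_i$ have area $\lesssim\tau^2$. Elsewhere $\rho^kD^k\Phi\lesssim\tau$. The contributions of the two sheets to $b$ that are linear in $\Phi$ cancel, so $b\lesssim\tau^2+\int(\Phi^2+|D\Phi|^2)\lesssim\tau^2$.

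Since $z$ is the distance to a minimal surface, a graph with bounded gradient has mean curvature given by
\begin{equation}\label{eq:graph}
-e^{2\omega}H=\cL\Phi+\mathsf N^{kl}(u,D\Phi)\,\partial_{kl}\Phi+O\bigl(\Phi^2+|D\Phi|^2+|\Phi||D^2\Phi|\bigr).
\end{equation}
Here $\mathsf N^{kl}$ and $\partial_u\mathsf N^{kl}$ are $O(|D\Phi|^2)$. The corresponding expression for the flat metric at $p_i$ is exactly $\Delta\Phi+\mathsf N^{kl}(u_i,D\Phi)\partial_{kl}\Phi$. For $R\geq\tau^{1/2}$ we have $\rho^2\cL\Phi\lesssim\tau^2$, and so \eqref{eq:graph} gives $\rho^2H\lesssim\tau^2+\tau^3\rho^{-2}\lesssim\tau^2$.

For $2\tau_i\leq R\leq\tau^{1/2}$, the bound $\beta_i=O(\ell\tau)$ gives the sharper estimates $\Phi=O(\tau(1+|s|))$ and $R^kD^k\Phi=O(\tau)$ for $k\geq1$. Freezing $u$ in $\mathsf N^{kl}$ changes $R^2H$ by $O(\tau^3/R)$. Comparing with the mean curvature in the flat metric, we get
\[
R^2H=(1+O(R))\,R^2H_{\mathrm{flat}}+O\bigl(\tau^2(1+|s|)\bigr).
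\]
In this region $S_0$ is a vertical displacement of the catenoid of size $O(\ell\tau R)$, with normal component $\zeta_i$. Therefore $R^2H_{\mathrm{flat}}=-\cL_0\zeta_i+O(\ell^2\tau^2R)$, and a direct computation gives $\cL_0\zeta_i=O(\ell\tau^2e^{-|s|})$. For $R\leq2\tau_i$, the ambient metric rescaled by $\tau_i^{-1}$ is smoothly within $O(\tau)$ of the flat one, so $R^2H=O(\tau^2)$. All these bounds hold with scale-invariant derivatives. The terms containing $b$ contribute $\lesssim\rho^2\tau^2$, which proves (i).

On a ball of radius comparable to $\rho$, the quantity $\rho H(S_f)$ is a uniformly smooth function of the rescaled $2$-jet of $f/\rho$, and so are the other local factors in $\cE$. The first two derivatives of $f\mapsto b(S_f)$ are $\lesssim1$. Since $\rho\geq\tau/C$, part (ii) follows.

By (i), up to an operator of norm $\lesssim\tau$ we have
\[
\bL f=\rho^2\bigl(\Delta_{S_0}+|A|^2+\mathrm{Ric}(\nu,\nu)\bigr)f-\rho^2\,\partial_\nu\Psi\cdot\frac1{4\pi}\int_{S_0}f\,\partial_\nu\Psi\,dA_{\bg_\xi}.
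\]
For $R\leq4\tau^{1/4}$, the surface and the ambient metric rescaled by $\rho^{-1}$ differ from the catenoid and the flat metric by $\lesssim\tau^{1/4}$, and the integral term is $\lesssim\tau^{1/2}\|f\|_2$. For $R\geq\frac12\tau^{3/4}$, each rescaled sheet differs from the rescaled torus by $\lesssim\tau/\rho\lesssim\tau^{1/4}$, and $\nu$ is equally close to $\pm\partial_z$. The remaining region contributes $\lesssim\tau^{3/2}\|f\|_2$ to the integral. This proves (iii).
\end{proof}

\subsection{The linearized equation}

Let $W_i$ be the function on $S_0$ that is supported in the parts $|s|\leq1$ of the necks of the $i$-th ring, where it equals $Z$ times a fixed non-negative bump function of $s$. We normalize it by $\int W_iZ\,ds\,d\theta=1$ on each of these necks.

\begin{proposition}\label{prop:linear}
For every invariant $E\in C^{0,1/2}(S_0)$, there are a unique invariant $f\in C^{2,1/2}(S_0)$ and a unique $\lambda\in\bR^j$ such that
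\[
\bL f=E-\sum_i\lambda_iW_i,\qquad\int fW_i\,d\hat A=0\quad\text{for all }i .
\]
They satisfy $\|f\|_2+|\lambda|\lesssim\|E\|_0$.
\end{proposition}

\begin{proof}
The problem is Fredholm of index zero. It suffices to construct $(f,\lambda)$, linear in $E$, that satisfies the constraints and the bound and solves the equation up to an error $\lesssim\tau^{1/4}\|E\|_0$. A Neumann series then gives a right inverse, which is an inverse. Assume that $\|E\|_0=1$, and split $E=E_{\rm in}+E_{\rm out}$ with $E_{\rm out}=\chi(R/\tau^{1/2})E$.

\smallskip\noindent\textbf{Step 1: the necks.}
On the neck at $p_i$, the function $E_{\rm in}$ is even in $\theta$ and is supported in $|s|\leq s_*$, where $\tau_i\cosh s_*=2\tau^{1/2}$. Note that $s_*=O(\ell)$. Put $\lambda_i=\int E_{\rm in}Z\,ds\,d\theta$. We solve $\cL_0f_i=E_{\rm in}-\lambda_iW_i$ on $\bR\times\bS^1$ by separating the modes $\cos m\theta$.

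On the sum of the modes $m\geq2$ we have $-\cL_0\geq-\partial_s^2+2$. This gives a solution that is $\lesssim1$ and decays faster than $e^{s_*-|s|}$. For the mode $m=1$, with right-hand side $E_1(s)\cos\theta$, we take the coefficient
\[
\sech s\int_0^s\cosh^2s'\int_{-\infty}^{s'}E_1(s'')\sech s''\,ds''\,ds' .
\]
By the choice of $\lambda_i$, the inner integral is $O(e^{-|s'|})$ and vanishes for $|s'|\geq s_*$. The solution is therefore $O(\min\{1,e^{s_*-|s|}\})$. We add a bounded multiple of $Z$ to make it orthogonal to $W_i$. For $m=0$ we use variation of parameters with the homogeneous solutions $\tanh s$ and $s\tanh s-1$.

In this way we obtain $f_i\lesssim1$ for $R\leq4\tau^{1/4}$. On the two ends,
\begin{equation}\label{eq:inner}
f_i-\fa_i^\pm\lesssim\frac{\tau^{1/2}}R\quad\text{for }2\tau^{1/2}\leq R\leq4\tau^{1/4},\qquad \fa_i^\pm:=\fb_i^\pm\fl_i+\fc_i^\pm,
\end{equation}
with constants $\fb_i^\pm,\fc_i^\pm\lesssim1$. By adding multiples of $s\tanh s-1$ and $\tanh s$, we may give $\fb_i^e$ and $\fc_i^o$ any values $\lesssim1$. This does not change $\fb_i^o$, $\fc_i^e$, or the orthogonality to $W_i$.

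\smallskip\noindent\textbf{Step 2: the sheets.}
With $\Theta^\pm=e^{2\omega}\rho^{-2}E_{\rm out}^\pm$, we solve on $T$ the equations
\[
\cL^\sharp v^o=\Theta^o+\sum_i\fb_i^o\mathsf d_i,\qquad\cL v^e=\Theta^e+\sum_i\fb_i^e\mathsf d_i,\qquad\lim_{R\to0}(v^e-\fb_i^e\fl_i)=\fc_i^e .
\]
The unknowns are $v^o$, $v^e$ and $\fb^e$. The Green's function of $\Delta-1$ has a logarithmic singularity, and
\[
\sup_{p\in T}\int_{\{R\geq\tau^{1/2}\}}\rho^{-2}\bigl(1+|\log\operatorname{dist}(p,\cdot)|\bigr)\,du\,d\vartheta\lesssim1 .
\]
Hence $(\Delta-1)^{-1}\Theta^\pm\lesssim1$ pointwise. Subtracting $(\Delta-1)^{-1}$ of the known sources leaves right-hand sides of $L^2$ norm $\lesssim1$. The first equation is then solved by inverting $\cL^\sharp$, and the other two by Lemma~\ref{lem:LD}(iii).

This determines $\fb_i^e\lesssim1$, and we set $\fc_i^o:=\lim_{R\to0}(v^o-\fb_i^o\fl_i)\lesssim1$. The functions $v^\pm=v^e\pm v^o$ are $\lesssim1$ for $R\geq\tau$. On the disc $R\leq\tau^{1/2}$, the difference $v^\pm-\fa_i^\pm$ is $\lesssim1$, vanishes at the center, and has Laplacian $\lesssim1+|\log R|$. The interior gradient estimate yields
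\begin{equation}\label{eq:outer}
v^\pm-\fa_i^\pm\lesssim\tau^{-1/2}R\qquad\text{for }R\leq\tfrac12\tau^{1/2}.
\end{equation}

\smallskip\noindent\textbf{Step 3: patching.}
Let $f=f_i$ for $R\leq\tau^{3/4}$, let $f^\pm=v^\pm$ for $R\geq2\tau^{1/4}$, and in between set
\[
f^\pm=\fa_i^\pm+\bigl(1-\chi(R/\tau^{1/4})\bigr)(f_i-\fa_i^\pm)+\chi(R/\tau^{3/4})(v^\pm-\fa_i^\pm).
\]
Schauder estimates upgrade the bounds of Steps 1 and 2 to $C^{2,1/2}$ bounds where they are used, so $\|f\|_2\lesssim1$.

In the intermediate region, $\bL$ and both model operators of Lemma~\ref{lem:errors}(iii) agree up to $\lesssim\tau^{1/4}$ with $(R\partial_R)^2+\partial_\theta^2$, which annihilates $\fa_i^\pm$. The two cutoffs equal $1$ on the supports of $E_{\rm in}$ and $E_{\rm out}$, respectively. The terms in which they are differentiated are $\lesssim\tau^{1/4}$ by \eqref{eq:inner} and \eqref{eq:outer}. Finally, replacing $v^o$ by $f^o$ changes the integral in $\cL^\sharp$ by $\lesssim\tau^{1/2}$. Lemma~\ref{lem:errors}(iii) therefore gives $\|\bL f-E+\sum_i\lambda_iW_i\|_0\lesssim\tau^{1/4}$, as required.
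\end{proof}

\subsection{Balancing}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
We first solve the equation up to the functions $W_i$. We then compute the remaining obstruction and remove it by the choice of $(\xi,x)$.

\smallskip\noindent\textbf{Step 1: the reduced problem.}
By Lemma~\ref{lem:errors} and Proposition~\ref{prop:linear}, the contraction principle applies in the ball $\|f\|_2\leq\tau^{3/2}$. It gives a unique invariant solution in this ball of
\begin{equation}\label{eq:reduced}
\cE(f)=\sum_i\lambda_iW_i,\qquad\int fW_i\,d\hat A=0,
\end{equation}
and this solution satisfies $\|f\|_2+|\lambda|\lesssim\tau^2$. Since $\|f\|_2=o(\tau)$, the surface $S:=S_f$ is embedded and has genus $j\ell+1$. It also satisfies $b(S)\lesssim\tau^2$.

We identify the initial surfaces for nearby parameters by equivariant diffeomorphisms that preserve the coordinates $(s,\theta)$ on $|s|\leq1$. For each fixed $\ell$, the implicit function theorem shows that $(f,\lambda)$ is smooth in $(\xi,x)$. Define
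\[
F(\xi,x):=\cP_\xi(S).
\]

\smallskip\noindent\textbf{Step 2: the multipliers.}
On one neck, we integrate \eqref{eq:reduced} against $Z_*:=\bigl(1-\chi(2R/\tau^{1/2})\bigr)Z$ with respect to $ds\,d\theta$. We have $\|\cL_0Z_*\|_{L^1}=O(\tau^{1/2})$. Hence the terms $\bL f$ and $\cQ(f)$ contribute $\lesssim\tau^{9/4}$, by parts (ii) and (iii) of Lemma~\ref{lem:errors}. Part (i) of that lemma and Green's identity give
\begin{equation}\label{eq:lambda}
\lambda_i=-\int_{\bR\times\bS^1}Z\,\cL_0\zeta_i\,ds\,d\theta+O(\tau^2)=-4\pi\beta_i\tau_i+O(\tau^2).
\end{equation}
Here we used that $Z\,\partial_s\zeta_i-\zeta_i\,\partial_sZ\to\pm2\beta_i\tau_i\cos^2\theta$ as $s\to\pm\infty$.

\smallskip\noindent\textbf{Step 3: the gradient of $F$.}
By \eqref{eq:reduced}, the first variation of $\cP_\xi$ at $S$ is supported in the parts $|s|\leq1$ of the necks. There, the velocity of $S$ under a change of parameters is a sum of two terms. The first comes from the variation $\dot f$ of $f$. It contributes nothing by \eqref{eq:E}, because differentiating the constraints gives $\int\dot fW_i\,ds\,d\theta=0$.

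The second term is the velocity with $f(s,\theta)$ held fixed. Since $\nabla_{\xi,x}\tau_i\lesssim\tau$, it differs from the velocity of the center of the neck by $\lesssim\tau$. In particular it is bounded. When $x_k$ varies, the center of a neck in the $i$-th ring has velocity $\delta_{ik}L\,\partial_u$. The normal component of this vector is $-\delta_{ik}Le^{\omega_i}Z$, up to an error $\lesssim\tau$. Summing over the necks, we obtain
\begin{equation}\label{eq:gradient}
\partial_{x_k}F=-\frac{\ell L}{4\pi}\sum_i\bigl(e^{\omega_i}\delta_{ik}+O(\tau^{1/2})\bigr)\lambda_i,\qquad\nabla_\xi F=\xi-\bm(S)+O(\ell|\lambda|).
\end{equation}
We combine this with \eqref{eq:expansion}, \eqref{eq:lambda} and $\nabla\cA=\xi-\bm(\gamma_\xi)$ to find
\[
\frac{\partial_{x_k}F}{\kappa L\ell^2\tau_k^2}=Y_k+O(\ell^{-1}),\qquad\nabla_\xi F=\nabla\cA+O(\tau),
\]
uniformly on $\cN$. For all large $\ell$, Proposition~\ref{prop:critical} provides a critical point of $F$ in $\cN$.

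\smallskip\noindent\textbf{Step 4: conclusion.}
At this critical point, the first identity in \eqref{eq:gradient} forces $\lambda=0$. The second then gives $\bm(S)=\xi$. Thus $S$ is critical for $\cP_\xi$ and the penalty term has vanishing first variation, so $S$ is minimal for $\bg$. By Section~\ref{sec:equation},
\[
\mathbf S_{M,j,\ell}:=\Pi(M\times S)\cong M\times\Sigma_{j\ell+1}
\]
is a closed embedded minimal hypersurface of $\bS^{n+1}$.

As $\ell\to\infty$, the $\bg$-area of $S$ is $4\pi\int_{\gamma_\xi}w\,d\sigma+o(1)$ with $\xi\in B$. The set $B$ does not depend on $j$, so (i) holds once $\ell_0(M,j)$ is large enough. At the critical points we have $\nabla\cA(\xi)=O(\tau)$. Hence the curves $\gamma_\xi$ subconverge to a simple closed $w$-geodesic, which proves (ii).

Finally, the integers divisible by some prime $j\in[j_0,J]$ have density $1-\prod(1-1/j)$, where the product runs over these primes. All but finitely many of them have the form $j\ell$ with $\ell\geq\ell_0(M,j)$. The product tends to zero as $J\to\infty$, so the genera that occur have density one.
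\end{proof}

\end{document}
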